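\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,titlesec}
\titleformat{\subsection}[runin]{\normalfont\bfseries}{\thesubsection.}{.5em}{}[.]
\titleformat{\subsubsection}[runin]{\normalfont\itshape}{}{0em}{}[.]
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\ee}{\mathrm e}
\newcommand{\cN}{\mathcal N}
\newcommand{\cV}{\mathcal V}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\per}{per}

\title{The Ramanujan Bound for Lifts of Regular Graphs\\ by Exponentially Large Groups}
\author{Claude}
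\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider lifts of a $d$-regular graph on $n$ vertices by a finite group $H$, for fixed $d\geq 3$. We show that, for every group, the nontrivial eigenvalues of a random lift of a random graph are bounded in absolute value by $2\sqrt{d-1}+O\bigl((n^{-1}\log(n|H|))^{2/15}\bigr)$. Hence every finite group acts freely, with $O(\log|H|)$ orbits, on a near-Ramanujan graph of any prescribed degree. For abelian groups we construct such lifts in deterministic polynomial time, which answers two questions of Jeronimo, Mittal, O'Donnell, Paredes, and Tulsiani \cite{JMOPT}. We also identify the threshold: abelian lifts can attain the Ramanujan bound asymptotically if and only if $\log|H|=o(n)$. The proof carries the skeleton expansion of Erd\H{o}s and Knowles \cite{EK3} over to graphs of bounded degree and to paths of length proportional to $n$.
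\end{abstract}

\section{Introduction}

The expansion of a $d$-regular graph $G$ is measured by $\lambda(G)$, the norm of its adjacency matrix on the functions of mean zero. By the Alon--Boppana theorem \cite{Nil}, $\lambda(G)\geq 2\sqrt{d-1}-o(1)$ for large graphs. Friedman \cite{Fri} proved that a random regular graph attains this bound asymptotically. A random graph, however, has no symmetry. The Ramanujan graphs of Lubotzky, Phillips, and Sarnak \cite{LPS} are Cayley graphs, but their construction restricts both the degree and the group.

In this paper we ask how much symmetry is compatible with optimal expansion when the degree and the group are both prescribed. We call a graph \emph{$\varepsilon$-near-Ramanujan} if $\lambda\leq 2\sqrt{d-1}+\varepsilon$.

\subsection{Lifts and symmetry}
A lift of an $n$-vertex graph by a finite group $H$ is a graph on which $H$ acts freely with $n$ orbits. The smaller $n$ is, the more symmetric the lift. Cyclic lifts underlie quasi-cyclic codes and the quantum codes of Panteleev and Kalachev \cite{PK}, and in both applications one wants $|H|$ to be as large as possible compared with $n$.

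For abelian groups there is an obstruction. Agarwal, Chandrasekaran, Kolla, and Madan \cite{ACKM} showed that abelian lifts cease to expand once $\log|H|$ exceeds a large multiple of $n$. Jeronimo, Mittal, O'Donnell, Paredes, and Tulsiani \cite{JMOPT} constructed $\varepsilon$-near-Ramanujan abelian lifts for
\begin{equation}\label{oldrange}
\log|H|\;\leq\; n^{\delta(d,\varepsilon)}\,,
\end{equation}
where $\delta(d,\varepsilon)\to0$ as $\varepsilon\to0$. Among their open problems, they asked whether the near-Ramanujan bound extends beyond \eqref{oldrange}, and whether abelian lifts can be derandomized in the whole range up to $\log|H|\asymp n$. They also asked about other families of groups.

\subsection{Long paths}
A lift has $n|H|$ eigenvalues, so a trace computation locates its spectral edge only if it involves paths of length at least $\log|H|$. In the exponential regime this length is proportional to $n$. Such a path may close a number of cycles proportional to $n$. The arguments of \cite{MOP,JMOPT}, which rely on the scarcity of short cycles in the base graph, no longer control it.

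A related difficulty occurs for random band matrices, whose statistics on small energy scales are governed by paths of polynomial length. Erd\H{o}s and Knowles \cite{EK1,EK3} expand in nonbacktracking powers, collapse the parallel stretches of the paths (the \emph{ladders}) to obtain a \emph{skeleton}, sum over the ladder lengths, and control the sum over skeletons by a counting bound that they call the \emph{2/3-rule}. We follow this scheme. In their setting every repeated use of an edge is suppressed by the large band width. At bounded degree there is no such small parameter, and the main new step is to resum the repeated traversals.

\subsection{Outline of results}
We prove that a random lift of a random regular graph is $\varepsilon$-near-Ramanujan as soon as $n\geq C\varepsilon^{-8}\log(2|H|)$, for every finite group $H$. This may be compared with the theorem of Alon and Roichman \cite{AR}, according to which $O(\log|H|)$ random elements define an expanding Cayley graph. Distributed over the edges of a base graph, the same number of random elements yields bounded degree and nearly optimal expansion.

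For abelian $H$ we give a deterministic polynomial-time construction for all $n\geq C(d,\varepsilon)\log(2|H|)$. Conversely, we show that an abelian lift with $\log|H|\geq\kappa n$ stays a fixed distance above the Ramanujan bound, however small the constant $\kappa>0$ is.

\subsection{Summary of previous related results}

\subsubsection*{Lifts of small order}
Bilu and Linial \cite{BL} used 2-lifts to construct expanders. Lifts satisfying a one-sided Ramanujan bound exist for $\mathbb Z_2$ \cite{MSS} and for certain other group representations \cite{HPS}. The two-sided bound can fail for every 2-lift of a given graph \cite{Xu,Bei}. Mohanty, O'Donnell, and Paredes \cite{MOP} proved that it holds up to $o(1)$ for a random 2-lift if short cycles are far apart.

\subsubsection*{Lifts of large order}
In \cite{ACKM} it is shown that a random cyclic lift $X$ of $G$ satisfies $\lambda(X)=O(\lambda(G))$ up to exponential order. Besides \eqref{oldrange}, the paper \cite{JMOPT} gives explicit lifts with $\lambda\leq\varepsilon d$ for large $d$ and $\log|H|\leq n^{\delta_0}$, and with $\lambda=O(\sqrt d\log d)$ for $\log|H|\asymp n$. To our knowledge, \eqref{oldrange} was the largest range in which the constant $2\sqrt{d-1}$ had been reached.

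\subsubsection*{Nonbacktracking expansions}
The expansion in Chebyshev polynomials used in \cite{EK1,EK3} goes back to Feldheim and Sodin \cite{FS}, where a sum over diagrams of the same form as \eqref{EV} below appears. Sodin \cite{So} applied the method to random regular graphs with random signs, on the Tracy--Widom scale.

\subsubsection*{Conventions}
We fix $d\geq3$ and set $q:=d-1$. The letters $C$ and $c$ denote large and small positive constants. They depend only on $d$, except in Theorem \ref{thm:explicit} and Section \ref{sec:explicit}, where they may also depend on $\varepsilon$. Graphs are finite and simple. We assume that $n>d$, and that $dn$ is even whenever a graph on exactly $n$ vertices is required.

\section{Setup and Results}

\subsection{Definitions and assumptions}
Let $G$ be a $d$-regular graph on $n$ vertices, with adjacency matrix $A$. A \emph{connection} of dimension $D$ assigns to each ordered pair of adjacent vertices a unitary $D\times D$ matrix $W_{xy}$, with $W_{yx}=W_{xy}^*$. We denote by $A_W$ the Hermitian $nD\times nD$ matrix with blocks $W_{xy}$ for adjacent $x,y$ and zero blocks elsewhere. Note that $\norm{A_W}\leq d$. A random connection is \emph{centred} if the matrices on different edges are independent and $\E W_{xy}=0$.

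A \emph{voltage assignment} in a finite group $H$ is a family $h_{xy}\in H$, indexed by the ordered adjacent pairs, with $h_{yx}=h_{xy}^{-1}$. The associated \emph{$H$-lift} $X$ has vertex set $V(G)\times H$, and $(x,g)$ is adjacent to $(y,gh_{xy})$. Let $W_{xy}$ be the action of $h_{xy}$, by right translation, on the functions on $H$ of mean zero. Then $D=|H|-1$ and
\begin{equation}\label{split}
\lambda(X)\;=\;\max\{\lambda(G),\norm{A_W}\}\,.
\end{equation}
If the voltages are independent and uniform, then $W$ is centred. If $H$ is abelian, then $A_W$ is the direct sum, over the nontrivial characters $\chi$, of the matrices $A_\chi$ defined by the connections $\chi(h_{xy})$.

\subsection{Arbitrary groups}
Our first theorem holds for every centred connection.

\begin{theorem}[Centred connections]\label{thm:main}
For all $n$ and $D$ there is a set $\mathcal G$, containing a fraction at least $1-Cn^{-1/6}$ of the $d$-regular graphs on $\{1,\dots,n\}$, with the following property. For every $G\in\mathcal G$ and every centred connection $W$ of dimension $D$ on $G$,
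\[
\P\biggl(\norm{A_W}>2\sqrt{q}+C\Bigl(\frac{\log(nD)}{n}\Bigr)^{2/15}\biggr)\;\leq\;\frac1n\,.
\]
\end{theorem}

\begin{theorem}[Random lifts]\label{thm:groups}
Let $H$ be a finite group, let $G$ be a uniformly random $d$-regular graph on $n$ vertices, and let $X$ be its $H$-lift with independent uniform voltages. Then
\[
\lambda(X)\;\leq\;2\sqrt q+C\Bigl(\frac{\log(n|H|)}{n}\Bigr)^{2/15}
\]
with probability tending to one as $n\to\infty$, uniformly in $H$. In particular, for every $\varepsilon\in(0,1)$, every finite group $H$ acts freely on an $\varepsilon$-near-Ramanujan $d$-regular graph with at most $C\varepsilon^{-8}\log(2|H|)$ orbits.
\end{theorem}

\subsection{Abelian groups}
In the next theorem the group is given as a product of cyclic groups.

\begin{theorem}[Explicit lifts]\label{thm:explicit}
Fix $\varepsilon>0$. There are a constant $C$ and a deterministic algorithm with the following property. Given a finite abelian group $H$ and an integer $n\geq C\log(2|H|)$, the algorithm outputs in time $(n|H|)^{C}$ an $\varepsilon$-near-Ramanujan $H$-lift of a $d$-regular graph that has between $n$ and $Cn$ vertices.
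\end{theorem}

For instance, there are explicit near-Ramanujan graphs of every degree on $N$ vertices with a free action of a cyclic group of order at least $cN/\log N$. The following bound of Alon--Boppana type shows that the constant $C$ must diverge as $\varepsilon\to0$.

\begin{theorem}[Lower bound]\label{thm:lower}
Let $0<\kappa\leq c$ and $n\geq\kappa^{-3}$, and let $H$ be abelian with $\log|H|\geq\kappa n$. Then every $H$-lift $X$ of every $d$-regular graph on $n$ vertices satisfies
\[
\lambda(X)\;\geq\;2\sqrt q+\frac{c\,\kappa^2}{|\log\kappa|^2}\,.
\]
\end{theorem}

Together with the Alon--Boppana theorem, Theorems \ref{thm:groups} and \ref{thm:lower} immediately give the threshold.

\begin{corollary}
Let $H_j$ be finite abelian groups and let $n_j\to\infty$. There exist $H_j$-lifts $X_j$ of $d$-regular graphs on $n_j$ vertices with $\lambda(X_j)\to2\sqrt{d-1}$ if and only if $\log|H_j|=o(n_j)$.
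\end{corollary}

\begin{remark}
For an arbitrary group, Theorem \ref{thm:lower} applies with $|H|$ replaced by $|H/[H,H]|$, since an $H$-lift covers an $H/[H,H]$-lift. No lower bound in terms of $|H|$ alone is possible, as the Cayley graphs of \cite{LPS} show.
\end{remark}

\subsection{Structure of the proof}
In Section \ref{sec:expansion} we reduce Theorem \ref{thm:main} to counting pairs of nonbacktracking paths that use no edge exactly once. In Section \ref{sec:main} we group these pairs according to the subgraph they cover. We first sum over the pairs on a fixed subgraph, which produces a Green function. We bound this Green function by removing long ladders one at a time. We then sum over the subgraphs using the 2/3-rule, and only this step uses the randomness of $G$.

Sections \ref{sec:explicit} and \ref{sec:lower} treat abelian groups. The first uses a stability property of nonbacktracking powers to pass to an explicit base graph. The second exploits that, in an abelian lift, crossing paths may exchange their tails without changing their total voltage.

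\subsection{Outlook and generalizations}
We do not determine the optimal error. Theorems \ref{thm:groups} and \ref{thm:lower} show that, for abelian groups, it lies between two powers of $n^{-1}\log|H|$. The heuristic of Section \ref{sec:heuristic} suggests that the exponent for random lifts is $2/3$. For nonabelian groups, Theorem \ref{thm:groups} gives a randomized polynomial-time construction, which we have not derandomized.

\section{The nonbacktracking path expansion}\label{sec:expansion}

\subsection{Expansion in nonbacktracking powers}
A path $\omega=(x_0,\dots,x_k)$ is \emph{nonbacktracking} if $x_{i+2}\neq x_i$ for all $i$. Paths may revisit vertices and edges. Set $W_\omega:=W_{x_0x_1}\cdots W_{x_{k-1}x_k}$. Let $A_W^{(k)}$ be the matrix whose $(x,y)$ block is the sum of $W_\omega$ over the nonbacktracking paths of length $k$ from $x$ to $y$. Since $W_{xy}W_{yx}=1$, we have $A_W^2=A_W^{(2)}+d$ and $A_WA_W^{(k)}=A_W^{(k+1)}+qA_W^{(k-1)}$ for $k\geq2$. Hence, for $k\geq1$,
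\[
A_W^{(k)}=p_k(A_W)\,,\qquad
p_k(x):=q^{k/2}\Bigl(U_k\bigl(\tfrac{x}{2\sqrt q}\bigr)-\tfrac1q\,U_{k-2}\bigl(\tfrac{x}{2\sqrt q}\bigr)\Bigr)\,,
\]
where $U_k(\cosh\theta)=\sinh((k+1)\theta)/\sinh\theta$ is the Chebyshev polynomial of the second kind. We have $(U_k-U_{k-2})(\cosh\theta)=2\cosh k\theta$, and $|U_k|\leq(k+1)\ee^{k\theta}$ on $[-\cosh\theta,\cosh\theta]$. Therefore, for $\theta\geq0$,
\begin{align}
|p_k(x)|&\geq q^{k/2}\ee^{k\theta} &&\text{if } |x|\geq2\sqrt q\cosh\theta\,,\label{plower}\\
|p_k(x)|&\leq 2(k+1)q^{k/2}\ee^{k\theta} &&\text{if } |x|\leq2\sqrt q\cosh\theta\,.\label{pupper}
\end{align}
Moreover, $p_k(d)=dq^{k-1}$.

A pair $(\omega,\omega')$ of nonbacktracking paths of length $k$ is \emph{admissible} if the paths have the same initial vertex and the same final vertex, and no edge is traversed exactly once by the two paths together. Let $\cN_k$ be the number of admissible pairs in $G$.

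\begin{lemma}\label{lem:markov}
For every centred connection of dimension $D$, every $k\geq1$, and every $\theta\geq0$,
\[
\P\bigl(\norm{A_W}\geq2\sqrt q\cosh\theta\bigr)\;\leq\;D\,q^{-k}\ee^{-2k\theta}\,\cN_k\,.
\]
\end{lemma}

\begin{proof}
The trace of $p_k(A_W)^2$ is the sum of $\tr W_\omega W_{\omega'}^*$ over pairs of nonbacktracking paths with common endpoints. If some edge is traversed exactly once, the term has expectation zero, as one sees by conditioning on the other edges. Every term is at most $D$ in absolute value. Thus $\E\tr p_k(A_W)^2\leq D\cN_k$, and the claim follows from \eqref{plower} and Markov's inequality.
\end{proof}

\subsection{Heuristic size of the path sum}\label{sec:heuristic}
This subsection is only a guide and is not used in the proofs. Suppose that every edge is traversed exactly twice, and that the subgraph covered by the paths has $s$ independent cycles. Typically it consists of about $3s$ ladders, meeting in threes. There are about $s^s$ ways to connect them and $(k/s)^{3s}$ ways to choose their lengths. In a random graph every cycle costs a factor $1/n$. We therefore expect
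\[
q^{-k}\cN_k\;\approx\; n\sum_s\Bigl(\frac{Ck^3}{s^2n}\Bigr)^s\;\approx\;n\exp\bigl(Ck^{3/2}n^{-1/2}\bigr)\,.
\]
Lemma \ref{lem:markov} with $k\asymp\theta^2n$ would then give $\theta^3\asymp n^{-1}\log(nD)$, which is Theorem \ref{thm:main} with the exponent $2/3$.

Repeated traversals cannot simply be averaged over $G$. A copy of the complete graph $K_{d+1}$ has only polynomially small probability, and it carries about $q^{2k}$ admissible pairs. Excluding dense subgraphs leaves no room to spare either. Two deep $q$-ary trees whose leaves are joined by long paths form a very sparse graph, and yet its nonbacktracking growth rate approaches the critical value $\sqrt q$. Lemma \ref{lem:green} below shows that sparse graphs cannot exceed this value by much.

\section{Proof of Theorems \ref{thm:main} and \ref{thm:groups}}\label{sec:main}

Throughout this section $\gamma\in(0,1]$ is a parameter, and $R$ is the smallest integer such that
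\begin{equation}\label{defR}
4q^{1-R/2}\;\leq\;\gamma^2\,.
\end{equation}
Thus $R\geq3$ and $q^R\leq C\gamma^{-4}$. The main estimate is the following.

\begin{proposition}\label{prop:main}
There are constants $\gamma_0\in(0,1)$ and $C_1\geq1$ such that the following holds. Let $n^{-1/15}\leq\gamma\leq\gamma_0$ and $k:=\lfloor\gamma^{14}n\rfloor$. Then a uniformly random $d$-regular graph on $n$ vertices satisfies
\[
\cN_k\;\leq\;Cn^4q^k\ee^{C_1\gamma k}
\]
with probability at least $1-Cn^{-1/6}$.
\end{proposition}

\subsection{Marked graphs and skeletons}

\begin{definition}
A \emph{marked graph} is a connected graph $\Gamma$ with at least one edge, together with two vertices $x$ and $y$, possibly equal, such that all other vertices have degree at least two. We denote its number of edges by $m$, its number of vertices by $v$, and its cycle rank by $s:=m-v+1$.

The \emph{nodes} of $\Gamma$ are $x$, $y$, and the vertices of degree at least three. They cut $\Gamma$ into paths, possibly closed, which we call \emph{ladders}. The \emph{skeleton} $\Sigma$ is the marked multigraph whose vertices are the nodes and whose edges are the ladders. We write $|\Sigma|$ for the number of ladders and $b_\sigma$ for the length of the ladder $\sigma$.
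\end{definition}

The union of the two paths of an admissible pair, marked by their endpoints, is a marked subgraph of $G$ with $m\leq k$. We call it the \emph{support} of the pair. Since the paths do not backtrack, they traverse each ladder in full whenever they enter it.

\begin{lemma}[2/3-rule]\label{lem:23}
A skeleton has at most $\frac23|\Sigma|+\frac43$ nodes, and $|\Sigma|\leq3s+1$. Up to isomorphism, there are at most $C^{s+1}(s+1)^s$ skeletons of cycle rank $s$, and at most
\begin{equation}\label{classes}
C^{s+1}k\Bigl(\frac{k^3}{(s+1)^2}\Bigr)^s
\end{equation}
marked graphs of cycle rank $s$ with at most $k$ edges.
\end{lemma}

\begin{proof}
Let $\ell$ be the number of nodes. All of them have degree at least three, except for at most two that have degree at least one. Hence $2|\Sigma|\geq3\ell-4$. Together with $s=|\Sigma|-\ell+1$, this gives the first two claims.

Choose a spanning tree of $\Sigma$, and detach each of the $s$ remaining edges at one end. The result is a tree with $|\Sigma|$ edges, and there are at most $4^{|\Sigma|}$ such trees. To recover $\Sigma$ we specify the $s$ new leaves, the vertices to which they are glued, and the two marks. This can be done in at most $2^{|\Sigma|+1}(|\Sigma|+1)^{s+2}$ ways. Summing over $|\Sigma|\leq3s+1$ gives the third claim.

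Finally, we may assume that $s\leq k$. For a given skeleton, the number of choices of $b_\sigma\geq1$ with $\sum_\sigma b_\sigma\leq k$ is
\[
\binom{k}{|\Sigma|}\leq\binom{k+3s+1}{3s+1}\leq\Bigl(\frac{5\ee k}{s+1}\Bigr)^{3s+1}\,,
\]
and \eqref{classes} follows.
\end{proof}

\subsection{Resummation of repeated traversals}
We use a variant of the notion of path degeneracy from \cite{NO}.

\begin{definition}
An \emph{$R$-thread} in a graph $F$ is a path $(v_0,\dots,v_R)$ whose interior vertices are distinct, differ from $v_0$ and $v_R$, and have degree two in $F$. We allow $v_0=v_R$. A graph is \emph{$R$-degenerate} if each of its nonempty subgraphs has a vertex of degree at most one, a component that is a cycle, or an $R$-thread.
\end{definition}

\begin{lemma}[Green function bound]\label{lem:green}
Let $\Gamma$ be an $R$-degenerate graph with degrees at most $d$, and let $N^{(t)}_{xy}$ be the number of nonbacktracking paths of length $t$ from $x$ to $y$ in $\Gamma$. With $\tau_0:=\sqrt q\,(1+\gamma)$ we have
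\[
\sum_{t\geq0}\tau_0^{-t}N^{(t)}_{xy}\;\leq\;8q\gamma^{-2}\,.
\]
\end{lemma}

\begin{proof}
Let $A_\Gamma$ and $\deg$ be the adjacency matrix and the degree matrix of $\Gamma$. Set $\Delta_\tau:=\tau^2-\tau A_\Gamma+\deg-1$. The recursions $N^{(2)}=A_\Gamma^2-\deg$ and $N^{(t+1)}=N^{(t)}A_\Gamma-N^{(t-1)}(\deg-1)$ for $t\geq2$ give the identity behind the Ihara--Bass formula \cite{Bass}:
\begin{equation}\label{bass}
\sum_{t\geq0}\tau^{-t}N^{(t)}\;=\;(\tau^2-1)\Delta_\tau^{-1}\qquad\text{for large }\tau\,.
\end{equation}
We shall prove that
\begin{equation}\label{positive}
\Delta_\tau\;\geq\;\gamma^2/2\qquad\text{for all }\tau\geq\tau_0\,.
\end{equation}
Each entry of the left-hand side of \eqref{bass} is a power series in $1/\tau$ with nonnegative coefficients. By \eqref{positive} it has no singularity in $[0,1/\tau_0]$. Pringsheim's theorem then shows that \eqref{bass} holds at $\tau_0$, and the lemma follows since $\tau_0^2\leq4q$.

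To prove \eqref{positive}, fix $\tau\geq\tau_0$ and set
\[
\alpha:=1+\gamma\,,\quad \psi:=\gamma^2/2\,,\quad \varphi:=\gamma+\psi\,,\quad \beta:=1+\varphi\,,\quad a:=\tau^2-1-d\varphi-\psi\,,\quad z:=\tau/\alpha\geq\sqrt q\,.
\]
For a subgraph $F$ and a real vector $f$ define
\[
Q_F(f)\;:=\;a\sum_{u\in V(F)}f_u^2+\sum_{uv\in E(F)}\bigl(\beta f_u^2+\beta f_v^2-2\tau f_uf_v\bigr)\,.
\]
Then $\langle f,\Delta_\tau f\rangle=Q_\Gamma(f)+\psi\norm f^2+\varphi\sum_u(d-\deg u)f_u^2$. It therefore suffices to show that $Q_F\geq0$ for all $F$.

We first record two inequalities:
\begin{equation}\label{twoineq}
a+\beta\;\geq\;\tau z\,,\qquad \beta\;\geq\;\tau\bigl(z^{-1}+z^{1-R}\bigr)\,.
\end{equation}
For the first, note that $a+\beta=\tau^2-q\varphi-\psi$, while $\tau^2-\tau z=\tau^2\gamma/\alpha\geq q\gamma+q\gamma^2\geq q\varphi+\psi$. For the second, note that $\beta=\tau z^{-1}+\psi$, while $\tau z^{1-R}=\alpha z^{2-R}\leq2q^{1-R/2}\leq\psi$ by \eqref{defR}. It follows that
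\[
a+2\beta\geq\tau(z+z^{-1})\geq2\tau\,,\qquad a\geq\tau z-\beta\geq q\alpha-\alpha-\psi>0\,.
\]

We now use induction on the number of vertices of $F$. In each case we delete some vertices, together with their edges, and check that the deleted terms of $Q_F$ have a nonnegative sum.

\emph{A vertex $u$ of degree at most one.} If $u$ is isolated, use $a>0$. If its only neighbour is $v$, use $2\tau f_uf_v\leq\tau zf_u^2+\tau z^{-1}f_v^2$ and \eqref{twoineq}.

\emph{A cycle component.} Its terms sum to at least $(a+2\beta-2\tau)\sum_uf_u^2\geq0$.

\emph{An $R$-thread.} We delete its interior vertices. Set $g_j:=z^{j-R/2}+z^{R/2-j}$, and on its edges use
\[
2f_{v_j}f_{v_{j+1}}\;\leq\;\frac{g_{j+1}}{g_j}f_{v_j}^2+\frac{g_j}{g_{j+1}}f_{v_{j+1}}^2\,.
\]
Since $g_{j-1}+g_{j+1}=(z+z^{-1})g_j$, each interior vertex is left with the coefficient $a+2\beta-\tau(z+z^{-1})\geq0$. Each end is left with the coefficient $\beta-\tau g_1/g_0$. This is nonnegative by \eqref{twoineq}, because $g_1/g_0\leq z^{-1}+z^{1-R}$.

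By $R$-degeneracy one of these cases always occurs, and \eqref{positive} follows.
\end{proof}

Applied directly to a support, Lemma \ref{lem:green} would charge a factor $\sqrt q$ for every step. We cannot afford this for the first two traversals of an edge, so we shorten the ladders before applying it. Define the \emph{total value} of the marked subgraphs of $G$ by
\begin{equation}\label{defV}
\cV_k\;:=\;\sum_{\Gamma\subset G\,:\,m(\Gamma)\leq k}q^{-m(\Gamma)+R(3s(\Gamma)+1)}\,.
\end{equation}

\begin{proposition}\label{prop:resum}
If every subgraph of $G$ with at most $k$ edges is $R$-degenerate, then
\[
\cN_k\;\leq\;C\gamma^{-4}q^k\ee^{2\gamma k}\,\cV_k\,.
\]
\end{proposition}

\begin{proof}
Fix a marked subgraph $\Gamma$ with $m\leq k$ edges. Let $\Gamma'$ be the marked graph with the same skeleton and with ladder lengths $b'_\sigma:=\min\{b_\sigma,R\}$. It is simple because $R\geq3$. By Lemma \ref{lem:23}, it has $m'\leq\min\{m,R(3s+1)\}$ edges.

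The graph $\Gamma'$ is $R$-degenerate. Indeed, a subgraph of $\Gamma'$ of minimum degree at least two is a union of whole ladders. If one of these has been shortened, it is an $R$-thread. Otherwise the subgraph is also a subgraph of $\Gamma$.

An admissible pair with support $\Gamma$ is determined by its two sequences of oriented ladders. It therefore corresponds injectively to a pair of nonbacktracking paths from $x$ to $y$ in $\Gamma'$. Let $t_1,t_2$ be their lengths, and let $\mu_\sigma\geq2$ be the total number of traversals of $\sigma$. Then
\[
t_1+t_2-2m'=\sum_\sigma(\mu_\sigma-2)b'_\sigma\leq\sum_\sigma(\mu_\sigma-2)b_\sigma=2k-2m\,.
\]
By Lemma \ref{lem:green} applied to $\Gamma'$, the number of admissible pairs with support $\Gamma$ is at most
\[
\tau_0^{2(k-m+m')}\Bigl(\sum_{t}\tau_0^{-t}N^{(t)}_{xy}\Bigr)^2\;\leq\;C\gamma^{-4}(1+\gamma)^{2k}\,q^{k-m+R(3s+1)}\,.
\]
It remains to sum over $\Gamma$.
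\end{proof}

\subsection{Summation over skeletons}
From now on $G$ is a uniformly random $d$-regular graph on $n$ vertices.

\begin{lemma}\label{lem:embed}
Let $\Gamma$ be a connected graph with $1\leq m\leq n$ edges and cycle rank $s$. The expected number of embeddings of $\Gamma$ into $G$ is at most $Cq^m(q/n)^{s-1}$.
\end{lemma}

\begin{proof}
We may work in the configuration model, which is simple with probability at least $c$ and is uniform conditionally on being simple \cite{Bol}. We may also assume that $v\leq n$. Once the images of the vertices are chosen, the half-edges can be chosen in at most $\prod_udq^{\deg u-1}=d^vq^{m+s-1}$ ways. The expectation is therefore at most
\[
q^{m+s-1}\,\frac{\prod_{i=0}^{v-1}d(n-i)}{\prod_{i=0}^{m-1}(dn-2i-1)}\,.
\]
We have $d(n-i)\leq dn-2i-1$ for $i\geq1$, and the ratio of the factors with $i=0$ is at most $2$. If $s\geq1$, the $s-1$ unmatched factors of the denominator are each at least $n$. If $s=0$, the one unmatched factor of the numerator is at most $dn$.
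\end{proof}

\begin{lemma}\label{lem:degenerate}
Let $k\leq n$ and $B:=R^3q^{3R}/n$. If $(k+1)B\leq c$, then with probability at least $1-CB$ every subgraph of $G$ with at most $k$ edges is $R$-degenerate.
\end{lemma}

\begin{proof}
Otherwise $G$ contains a connected subgraph $F$, with at most $k$ edges and minimum degree at least two, which is not a cycle and has no $R$-thread. Mark a vertex of $F$ of degree at least three. Then all nodes have degree at least three, and all ladders are shorter than $R$. Hence
\begin{equation}\label{bad}
s\geq2\,,\qquad|\Sigma|\leq3(s-1)\,,\qquad m\leq3R(s-1)\,.
\end{equation}
By Lemmas \ref{lem:23} and \ref{lem:embed}, the expected number of such $F$ is at most
\[
\sum_{s=2}^kC^{s+1}(s+1)^s\bigl(R^3q^{3R+1}/n\bigr)^{s-1}\;\leq\;C\sum_{s=2}^k(s+1)\bigl(C(s+1)B\bigr)^{s-1}\;\leq\;CB\,.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:main}]
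We have $1\leq k\leq n$ and $B\leq C\gamma^{-12}|\log\gamma|^3/n$. Thus $(k+1)B\leq C\gamma^2|\log\gamma|^3$, which is small if $\gamma_0$ is small, and $B\leq Cn^{-1/6}$. By Lemma \ref{lem:degenerate}, the hypothesis of Proposition \ref{prop:resum} holds with probability at least $1-Cn^{-1/6}$.

Next, \eqref{classes} and Lemma \ref{lem:embed} give
\begin{equation}\label{EV}
\E\cV_k\;\leq\;Cnkq^R\sum_{s\geq0}\frac1{(s+1)^{2s}}\Bigl(\frac{Ck^3q^{3R}}{n}\Bigr)^s\;\leq\;Cnkq^R\exp\Bigl(Ck\sqrt{kq^{3R}/n}\Bigr)\,,
\end{equation}
where we used $(2s)!\leq4^s(s+1)^{2s}$. Since $kq^{3R}/n\leq C\gamma^2$, the exponential is at most $\ee^{C\gamma k}$. With probability at least $1-1/n$ we have $\cV_k\leq n\,\E\cV_k$. The claim now follows from Proposition \ref{prop:resum}, because $\gamma^{-4}q^R\leq C\gamma^{-8}\leq Cn$.
\end{proof}

\subsection{Conclusion of the proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
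Set $\gamma:=(K\log(nD)/n)^{1/15}$ with a large constant $K$. If $\gamma>\gamma_0$, the claim follows from $\norm{A_W}\leq d$. Otherwise let $\mathcal G$ be the set of graphs satisfying the conclusion of Proposition \ref{prop:main}. We have $\gamma k\geq\frac12\gamma^{15}n=\frac K2\log(nD)$. Hence Lemma \ref{lem:markov} with $\theta=C_1\gamma$ yields, for $G\in\mathcal G$,
\[
\P\bigl(\norm{A_W}\geq2\sqrt q\cosh(C_1\gamma)\bigr)\;\leq\;CDn^4\ee^{-C_1\gamma k}\;\leq\;1/n\,,
\]
provided that $K$ is large enough. Finally, $\cosh(C_1\gamma)\leq1+C\gamma^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:groups}]
Huang, McKenzie, and Yau \cite{HMY} proved that, for fixed $d\geq3$, we have $\lambda(G)\leq2\sqrt q+n^{-2/3+o(1)}$ with probability tending to one. The first claim therefore follows from \eqref{split} and Theorem \ref{thm:main}. For the second, take an even $n\asymp C\varepsilon^{-8}\log(2|H|)$ with $C$ large.
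\end{proof}

\section{The explicit construction}\label{sec:explicit}

In this section we prove Theorem \ref{thm:explicit}. Fix $\theta\in(0,1]$ so small that
\[
\Lambda\ee^{\theta/2}\leq2\sqrt q+\varepsilon\,,\qquad\text{where}\quad\Lambda:=2\sqrt q\cosh2\theta\,.
\]
We use the following theorem of Paredes \cite{Par}, which builds on \cite{MOP}. For fixed $d\geq3$ and $\varepsilon'>0$, there is a deterministic algorithm that, given $n$, outputs in polynomial time an $\varepsilon'$-near-Ramanujan $d$-regular graph with $\Theta(n)$ vertices and girth $\Omega(\sqrt{\log n})$.

We let $G$ be such a graph with at least $n$ vertices, and from now on write $n$ for its number of vertices. Thus $n$ is large,
\begin{equation}\label{base}
\lambda(G)\leq2\sqrt q\cosh\theta\,,\qquad\text{and $G$ has girth}\quad g\geq c\sqrt{\log n}\,.
\end{equation}

\subsection{An exponential tail bound}
Let the voltages be independent and uniform, and let $\chi$ be a nontrivial character. The first lemma is essentially contained in \cite{MOP,JMOPT}. We derive it from Proposition \ref{prop:resum}.

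\begin{lemma}\label{lem:median}
For large $n$ we have $\P(\norm{A_\chi}\leq2\sqrt q\cosh\theta)\geq1/2$.
\end{lemma}

\begin{proof}
Take $\gamma:=\theta/2$, so that $R$ is a constant, and $k:=\lceil(\log n)^2\rceil$. The Moore bound of \cite{AHL} implies that a graph of girth at least $g$ with $v$ vertices and $(1+\eta)v$ edges, $\eta\geq0$, satisfies $v\geq(1+2\eta)^{(g-3)/2}$. Hence every connected subgraph of $G$ with at most $k$ edges satisfies $s-1\leq\eta_0v$, where $\eta_0:=C(\log k)/g\to0$.

A subgraph of minimum degree at least two satisfying \eqref{bad} would then have $m\leq3R\eta_0m<m$. So the hypothesis of Proposition \ref{prop:resum} holds. A connected graph with $m$ edges has at most $2nq^m$ embeddings into $G$. By \eqref{classes} we get
\[
\cV_k\;\leq\;2n\sum_{s\leq1+2\eta_0k}C^{s+1}(kq^R)^{3s+1}\;=\;\ee^{o(k)}\,,
\]
since $\eta_0\log k\to0$ and $\log n=o(k)$. Proposition \ref{prop:resum} and Lemma \ref{lem:markov} now bound the complementary probability by $\ee^{-\theta k+o(k)}$.
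\end{proof}

The next lemma says that the near-Ramanujan property survives arbitrary changes on a small fraction of the edges. The idea of gaining robustness by passing to a power of the graph is used in \cite{ABRS,SM}, and the expansion of the base graph is used to control small sets in \cite{BL,ACKM}.

\begin{lemma}[Stability]\label{lem:stable}
Let $L$ be the smallest positive integer with $10(L+1)\leq\ee^{\theta L}$. Let $W,W'$ be connections of dimension one on $G$ that differ on at most $q^{-2L}n/4$ edges. If $\norm{A_W}\leq2\sqrt q\cosh\theta$, then $\norm{A_{W'}}\leq\Lambda$.
\end{lemma}

\begin{proof}
Let $S$ be the set of vertices within distance $L$ of an edge on which $W$ and $W'$ differ. Then $|S|\leq q^{-L}n$. The matrix $A_{W'}^{(L)}-A_W^{(L)}$ vanishes outside $S\times S$, and its entries are bounded in absolute value by those of $2p_L(A)$.

Set $M:=q^{L/2}\ee^{\theta L}$. By \eqref{base} and \eqref{pupper}, the restriction of $p_L(A)$ to $S\times S$ has norm at most
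\[
dq^{L-1}|S|/n+2(L+1)M\;\leq\;2+2(L+1)M\,.
\]
Applying \eqref{pupper} also to $A_W$, we find
\[
\norm{p_L(A_{W'})}\;\leq\;4+6(L+1)M\;\leq\;10(L+1)M\;\leq\;q^{L/2}\ee^{2\theta L}\,.
\]
By \eqref{plower}, this is impossible if $\norm{A_{W'}}>\Lambda$.
\end{proof}

\begin{proposition}\label{prop:tail}
There is a constant $c_1>0$ such that $\P(\norm{A_\chi}>\Lambda)\leq2\ee^{-c_1n}$ for large $n$, uniformly in $H$ and $\chi\neq1$.
\end{proposition}

\begin{proof}
Consider a product probability space with $r$ coordinates and a set of probability at least $1/2$. By the bounded differences inequality \cite{McD}, the points at Hamming distance at least $t$ from this set have probability at most $2\ee^{-t^2/r}$. We apply this to the event of Lemma \ref{lem:median}, with $r=dn/2$ and $t=q^{-2L}n/4$, and use Lemma \ref{lem:stable}.
\end{proof}

\subsection{Conclusion of the proof of Theorem \ref{thm:explicit}}
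Set $k:=\lceil\theta^{-1}\log(3n|H|)\rceil$. If $n\geq C\log(2|H|)$ with $C$ large, then $d^{2k}\leq\ee^{c_1n}$. Define $\Phi:=\sum_{\chi\neq1}\tr A_\chi^{2k}$. By Proposition \ref{prop:tail},
\[
\E\Phi\;\leq\;n|H|\bigl(\Lambda^{2k}+2d^{2k}\ee^{-c_1n}\bigr)\;\leq\;3n|H|\Lambda^{2k}\;\leq\;\bigl(\Lambda\ee^{\theta/2}\bigr)^{2k}\,.
\]
By \eqref{split}, any voltage assignment with $\Phi\leq\E\Phi$ defines an $\varepsilon$-near-Ramanujan lift.

We find one by the method of conditional expectations. Write $H$ additively, and let $h(\omega)$ be the sum of the voltages along a path $\omega$. Then
\[
\Phi\;=\;\sum_\omega\bigl(|H|\,\mathbf 1(h(\omega)=0)-1\bigr)\,,
\]
where $\omega$ runs over all closed paths of length $2k$ in $G$. There are at most $nd^{2k}\leq(n|H|)^C$ of them.

Suppose that some voltages have been fixed. Then $h(\omega)=h_0+\sum_ef_eh_e$, where $h_0\in H$ is known, $e$ runs over the remaining edges, and $f_e\in\mathbb Z$ is the net number of traversals of $e$. Hence $h(\omega)$ is uniform on the coset $h_0+fH$, where $f$ is the greatest common divisor of the $f_e$, and $f=0$ if they all vanish. The conditional expectation of $\Phi$ can therefore be computed exactly in time $(n|H|)^C$. We fix the voltages one at a time, each time choosing a value that does not increase it. This concludes the proof.\qed

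\section{The lower bound}\label{sec:lower}

In this section we prove Theorem \ref{thm:lower}. Define $\theta\geq0$ by $\max\{\lambda(X),2\sqrt q\}=2\sqrt q\cosh\theta$. It suffices to show that $\theta\geq c\kappa/|\log\kappa|$, and we may assume that $\theta\leq\frac14\log q$. By \eqref{split}, both $\lambda(G)$ and $\norm{A_\chi}$ for $\chi\neq1$ are at most $2\sqrt q\cosh\theta$.

We use three integer parameters: a number of windows $J$, a large window length $w$, and a number of paths $m$. We set $L:=Jw$. Fix distinct vertices $u_1,\dots,u_m$ of $G$. A \emph{configuration} is a tuple $\omega=(\omega_1,\dots,\omega_m)$, where $\omega_i$ is a nonbacktracking path starting at $u_i$ with length between $1$ and $2L$. We write $|\omega|$ for the total length. We write $\omega\sim\omega'$ if the two configurations have the same multiset of final vertices and the same total voltage $\sum_ih(\omega_i)$. We shall estimate
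\[
\Xi\;:=\;\sum_{\omega\sim\omega'}q^{-(|\omega|+|\omega'|)/2}
\]
from above using the spectrum, and from below by exchanging tails.

\subsection{The spectral estimate}

\begin{lemma}\label{lem:upper}
If $|H|\geq q^{2Lm}$, then $\Xi\leq2(12L^2\ee^{2\theta L})^{2m}$.
\end{lemma}

\begin{proof}
Let $K_\chi:=\sum_{j=1}^{2L}q^{-j/2}p_j(A_\chi)$, and let $M_\chi$ be the restriction of $K_\chi K_\chi^*$ to $u_1,\dots,u_m$. We expand the permanent of $M_\chi$ and average over all characters. The result is the weighted number of triples $(\omega,\omega',\pi)$, where $\omega\sim\omega'$ and $\pi$ is a permutation matching the final vertices. Hence
\[
\Xi\;\leq\;\frac1{|H|}\sum_\chi\per M_\chi\,.
\]
The permanent of an $m\times m$ matrix $M$ is a diagonal matrix element of $M^{\otimes m}$ in a symmetrized unit vector, so $|\per M|\leq\norm M^m$ \cite{MN}. By \eqref{pupper}, $\norm{K_\chi}\leq12L^2\ee^{2\theta L}$ for $\chi\neq1$. For the trivial character the norm is at most $\sum_{j\leq2L}dq^{j/2-1}\leq6q^L$. The claim follows.
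\end{proof}

\subsection{Exchanging tails}
Choose $(u_1,\dots,u_m)$ uniformly among the tuples of distinct vertices. Given this choice, let $\omega_i$ be independent uniform nonbacktracking paths of length $L$ starting at $u_i$. Denote the directed edges of $\omega_i$ by $e^i_1,\dots,e^i_L$.

For $1\leq j\leq J$, we say that the paths $i\neq i'$ \emph{cross in window $j$} if there are $a,b$ strictly between $(j-1)w$ and $jw$ such that
\begin{equation}\label{cross}
e^i_a=e^{i'}_b\,,\qquad e^i_{a+1}\neq e^{i'}_{b+1}\,.
\end{equation}
This defines a graph on $\{1,\dots,m\}$. Choose a maximum matching in it, and for each matched pair choose one pair $(a,b)$ as in \eqref{cross}, which we call a \emph{switch}. Let $Z_j$ be the number of switches in window $j$, and $Z:=\sum_jZ_j$.

\begin{lemma}\label{lem:switch}
We have $\E\,2^Z\leq\E\,\Xi$.
\end{lemma}

\begin{proof}
Select any subset of the switches. Start a particle at each $u_i$ and let it follow $\omega_i$. A particle that has just traversed $e^i_a$ at a selected switch continues along $\omega_{i'}$ with $e^{i'}_{b+1}$, and vice versa.

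Each path has at most one switch in each window. Hence each particle crosses each window in at most $2w$ steps, and at the end of the window the particles again occupy the $m$ paths bijectively. Their trajectories are nonbacktracking. Together they use the same multiset of directed edges as $\omega$, and they have the same final vertices. Since $H$ is abelian, they form a configuration $\omega'\sim\omega$ with $|\omega'|=Lm$.

Different subsets give different configurations. Indeed, in the first window in which two subsets differ, some particle arrives at a switch with the same history in both cases and leaves it along different edges, by \eqref{cross}. Finally, given the starting points, each $\omega$ has probability $(dq^{L-1})^{-m}\leq q^{-Lm}$. The claim follows.
\end{proof}

\begin{lemma}\label{lem:many}
There is a constant $c_2\in(0,1]$ such that, if $w\geq C$ and $m:=\lfloor c_2n/(4w^2)\rfloor\geq2$, then $\E Z_j\geq c_2^2m/64$ for all $j$.
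\end{lemma}

\begin{proof}
Suppose first that the starting points are independent and uniform. Then the paths are independent stationary Markov chains on the $dn$ directed edges.

Given $e_a$, the probability that $e_{a\pm t}$ equals a prescribed edge is at most $q^{-t}$ times the largest entry of $p_t(A)$. By \eqref{pupper}, it is therefore at most
\[
\pi_t\;:=\;2/n+2(t+1)q^{-t/2}\ee^{\theta t}\,.
\]
Since $\theta\leq\frac14\log q$ and $n\geq w^2$, we have $\sum_{t=0}^w\sqrt{\pi_t}\leq C$.

Let $Y$ be the number of pairs $(a,b)$ in window $j$ that satisfy \eqref{cross} for the paths $1$ and $2$. Then $\E Y=(w-1)^2(1-1/q)/(dn)$. Given $e^1_a=e^2_b$, the probability that $e^1_{a'}=e^2_{b'}$ is at most $\sqrt{\pi_{|a'-a|}\pi_{|b'-b|}}$, by the Cauchy--Schwarz inequality. Thus $\E Y^2\leq Cw^2/n$, and
\[
\P(Y>0)\;\geq\;\frac{(\E Y)^2}{\E Y^2}\;\geq\;\frac{2c_2w^2}n
\]
for some $c_2\in(0,1]$. By a union bound conditional on path $1$, the probability that it crosses both path $2$ and path $3$ in window $j$ is at most $(w^2/(dn))^2$.

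We now condition the starting points to be distinct. The first probability decreases by at most $1/n$, so it remains at least $c_2w^2/n$ for large $w$. The second at most doubles, so it is at most $(w^2/n)^2$.

The size of a maximum matching is at least the number of edges minus the number of pairs of adjacent edges. With $\rho:=mw^2/n\in[c_2/8,c_2/4]$, we conclude that
\[
\E Z_j\;\geq\;\binom m2\frac{c_2w^2}n-m\binom{m-1}2\frac{w^4}{n^2}\;\geq\;\frac m4\,\rho\,(c_2-2\rho)\;\geq\;\frac{c_2^2m}{64}\,.\qedhere
\]
\end{proof}

\subsection{Conclusion of the proof of Theorem \ref{thm:lower}}
Set
\[
c_3:=\frac{c_2^2\log2}{64}\,,\qquad J:=\bigl\lceil20\,c_3^{-1}|\log\kappa|\bigr\rceil\,,\qquad w:=\bigl\lceil\kappa^{-1}J\log q\bigr\rceil\,,
\]
and take $m$ as in Lemma \ref{lem:many}. For small $\kappa$ we have $L\leq\kappa^{-2}$, and $m\geq2$ because $n\geq\kappa^{-3}$. Moreover,
\[
2Lm\log q\;\leq\;\frac{Jn\log q}{2w}\;\leq\;\kappa n\;\leq\;\log|H|\,.
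\]
Hence Lemmas \ref{lem:upper}--\ref{lem:many} apply. With Jensen's inequality they give
\[
c_3Jm\;\leq\;\log\E\,2^Z\;\leq\;\log2+2m\log(12L^2)+4\theta Lm\,.
\]
For small $\kappa$ we have $1+2\log(12L^2)\leq10|\log\kappa|\leq c_3J/2$. Dividing by $m$, we obtain $c_3J/2\leq4\theta Jw$. Therefore $\theta\geq c_3/(8w)\geq c\kappa/|\log\kappa|$, which concludes the proof.\qed

\end{document}
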